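\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\F}{\mathbb F}
\newcommand{\m}{\mathfrak m}
\newcommand{\CO}{\mathcal O}
\newcommand{\CE}{\mathcal E}
\newcommand{\CX}{\mathcal X}
\newcommand{\CY}{\mathcal Y}
\newcommand{\CT}{\mathcal T}
\newcommand{\pH}{{}^{\mathrm p}\mathcal H}
\newcommand{\pD}{{}^{\mathrm p}D}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\newtheorem*{theorem}{Theorem}
\newtheorem*{proposition}{Proposition}
\newtheorem*{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{questions}{Questions}

\begin{document}

\title{Local fundamental groups are finitely presented, except on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the local \'etale fundamental group of a normal variety of dimension at least three in characteristic $p$ is finitely presented, and that this can fail in dimension two.
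\end{abstract}

\maketitle

In \cite{SGA2} XIII 3.1 Grothendieck conjectured that the fundamental group of the punctured spectrum of a complete normal local ring of dimension $\ge 2$, with algebraically closed residue field of characteristic $p$, is finitely generated, and that its maximal prime-to-$p$ quotient is finitely presented. For a complex singularity the whole group is finitely presented, the link being a compact polyhedron. The fundamental group of a proper variety in characteristic $p$ is finitely presented too, by Esnault--Shusterman--Srinivas \cite{ESS} and Lara--Srinivas--Stix \cite{LSS}. We settle the corresponding local question for normal varieties in characteristic $p$. The whole local group is finitely presented in dimension $\ge 3$, and it need not be in dimension $2$.

The difficulty is that a covering of the punctured spectrum may be wildly ramified along exceptional divisors. Gabber proved that in dimension $2$ there are finitely many coverings with a given group (\cite{ILO} XXI), and Suzuki \cite{Su} that the maximal pro-nilpotent quotient is finitely generated. For strongly $F$-regular singularities the group is finite \cite{CST}.

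As in \cite{ESS}, we count relations by means of $H^2$. For coefficients prime to $p$ the estimate comes from the singular support \cite{B} and the characteristic cycle \cite{S}, through a theorem of Sawin \cite{Sw}. For coefficients of characteristic $p$ it comes from the test elements of Hochster and Huneke \cite{HH}. The example in dimension $2$ is made from an infinite unramified tower of curves over a finite field in which one point splits completely.

\section{Main results}

\subsection{} \emph{Conventions and notation.} Throughout, $k$ is an algebraically closed field of characteristic $p>0$, and $x$ is a closed point of a normal $k$-variety $X$ of dimension $d\ge2$. Let $(A,\m)$ be the Henselization of $\CO_{X,x}$. Put
\[
U:=\Spec A\smallsetminus\{\m\},\qquad \pi:=\pi_1(U).
\]
We may and do assume that $X$ is closed in $\mathbb A^n$ and $x=0$.

Generation and presentation are understood in the profinite sense. An \emph{$\F_\ell$-local system} is a finite-dimensional continuous $\F_\ell$-representation $M$ of $\pi$, viewed also as a sheaf on $U$; the prime $\ell$ may equal $p$. The group $H^2(\pi,M)$ is the subgroup of $H^2(U,M)$ formed by the classes that vanish on some finite \'etale covering. For a module $T$, we write $T[f_1,\dots,f_a]$ for the submodule killed by all the $f_i$.

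\subsection{} Here is the principal result.

\begin{theorem}
(i) If $d\ge3$, then $\pi$ is finitely presented.

(ii) Over every $k$ there is a normal surface $X$ with a point $x$ such that $H^2(\pi,\F_p)$ is infinite. This $\pi$ is not finitely presented.
\end{theorem}

In (i) the singularity need not be isolated or Cohen--Macaulay. Part (i) follows from 1.4, and (ii) is proved in \S5.

\subsection{} Over a finite field the exception disappears once Frobenius is adjoined. Suppose $k=\bar\F_q$ and $(X,x)$ is defined over $\F_q$. Let $\pi^{\rm ar}$ be the fundamental group of the punctured Henselization over $\F_q$. It is an extension of $\hat{\mathbb Z}$ by $\pi$.

\begin{theorem}
The group $\pi^{\rm ar}$ is finitely presented for every $d\ge2$.
\end{theorem}

The proof is in 4.6.

\subsection{} We use Lubotzky's criterion (\cite{L} 0.3; see also \cite{ESS} \S1). A finitely generated profinite group $G$ is finitely presented if and only if there is a constant $c$ with $\dim H^2(G,M)\le c\dim M$ for all primes $\ell$ and all finite $\F_\ell[G]$-modules $M$. So 1.2(i) results from the next two statements.

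\begin{proposition}
The group $\pi$ is finitely generated for every $d\ge2$.
\end{proposition}

\begin{theorem}
If $d\ge3$, there is a constant $c=c(X,x)$ such that
\[
\dim H^2(U,M)\le c\cdot\rk M
\]
for every prime $\ell$ and every $\F_\ell$-local system $M$.
\end{theorem}

The proposition is proved in \S2. The theorem is proved in \S3 for $\ell\ne p$ and in \S4 for $\ell=p$. Below, $r:=\rk M$, and $O(r)$ denotes a quantity bounded by $r$ times a constant independent of $\ell$ and $M$.

\begin{questions}
(i) We treat only singularities of varieties. Does 1.2(i) hold for all complete normal local rings with algebraically closed residue field, including those of mixed characteristic?

(ii) For $d=2$, is the maximal pro-$p$ quotient of $\pi$ finitely presented?
\end{questions}

\section{Hypersurface sections and generators}

\subsection{} For $f\in\m$ let $U_f\subset U$ be the closed subscheme $f=0$.

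\begin{lemma}
There is a nonzero $f\in\CO(X)$ vanishing at $x$ such that $U_f$ is normal. If $d\ge3$, then $U_f$ is the punctured Henselization of a normal variety of dimension $d-1$ at a closed point, and $\pi_1(U_f)\to\pi$ is surjective.
\end{lemma}

\begin{proof}
The polynomials of degree $\le2$ without constant term embed $\mathbb A^n\smallsetminus\{0\}$ in a projective space. By Seidenberg's theorem, a general such $f$ cuts out a normal subscheme of $X\smallsetminus\{x\}$.

Let $d\ge3$, and let $B$ be the normalization of $A$ in a connected finite \'etale covering of $U$. It is local, normal and excellent, so $\hat B$ is a domain of dimension $\ge3$. By Grothendieck's connectedness theorem (\cite{SGA2} XIII 2.1), the punctured spectrum of $\hat B/f$ is connected, hence so is that of $B/f$. This gives the surjectivity. For $B=A$ it shows that the normalization of the hypersurface $f=0$ has a single point over $x$.
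\end{proof}

\subsection{} \emph{Proof of the proposition in 1.4.} By 2.1 we can assume that $d=2$. It is enough to bound the number of generators of every finite quotient $G$ of $\pi$. We compactify the covering by patching it with a Katz--Gabber covering. This method of compactification is due to Sa\"idi, see \cite{Sai}.

(a) Let $B$ be the normalization of $A$ in the $G$-covering. Let $t$ be the function from 2.1, so $\hat A/t$ is reduced. Choose $u\in\m$ which is not a $p$th power in the fraction field of any branch of $\hat A/t$. This is possible since each branch excludes a proper $k$-subspace of $\m$. The normal rings $\hat A\subset\hat B$ are finite and free over $k[[u,t]]$, and they are \'etale over the prime $(t)$. Reducing modulo $t$ and inverting $u$, we get a $G$-torsor of finite \'etale $k((u))$-algebras.

By the Katz--Gabber theorem (\cite{K} 1.4.1), finite \'etale coverings of $\Spec k((u))$ extend functorially to finite \'etale coverings of $\mathbb G_m$ that are tame at $u=\infty$. Extend our two coverings, and normalize over $\Spec k[u^{-1}]$. We get smooth curves $V_B\to V_A$. This map is a $G$-torsor away from $u=\infty$, and all stabilizers have order prime to $p$.

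(b) Put $R:=k[[t]]$, $K:=k((t))$. A vector bundle on $\mathbb P^1_R$ is the same as a pair of finite projective modules over $k[[u,t]]$ and $k[u^{-1}][[t]]$ with an identification over $k((u))[[t]]$, compatibly with tensor products.\footnote{Glue modulo each power of $t$, then apply Grothendieck's existence theorem.} Over $k((u))[[t]]$ the algebras $\hat B$ and $\CO(V_B)[[t]]$ become \'etale with the same reduction, so they are canonically identified. The same holds for $A$. We obtain finite flat $\mathbb P^1_R$-schemes $\CX_B\to\CX_A$, with $G$ acting on $\CX_B$. The scheme $\CX_A$ does not depend on $G$.

Looking at the completions at closed points, we see that both schemes are normal. We also see that $\CX_{B,K}\to\CX_{A,K}$ is a $G$-torsor away from $u=\infty$, with stabilizers of order prime to $p$ over $u=\infty$.

(c) The curve $\CX_{B,K}$ is geometrically irreducible. Indeed, let $R'$ be the normalization of $R$ in a finite separable extension of $K$. Then $\CX_{B,R'}$ is Cohen--Macaulay, with regular generic fiber and generically reduced special fiber, so it is normal. It is connected, being finite and flat over $\mathbb P^1_{R'}$ with a single point over $u=t=0$.

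Let $C$ be the normalization of $\CX_{A,\bar K}$, of genus $g$, and let $S\subset C$ be the set of points over $u=\infty$. We have shown that $G$ is a quotient of the tame fundamental group of $C\smallsetminus S$. By \cite{SGA1} XIII 2.12 it has $2g+|S|$ generators, and this number does not depend on $G$.\qed

\section{The estimate for $\ell\ne p$}

In this section $\Lambda=\F_\ell$ with $\ell\ne p$, and $d\ge3$. The case $d=3$ is in 3.2, and the induction on $d$ is in 3.3--3.4.

\subsection{} Since $X$ is normal, the local cohomology of $\Lambda$ at every non-generic geometric point vanishes in degrees $\le1$. By the definition of the perverse t-structure \cite{BBD}, this has the following consequences.

(i) The sheaf $\Lambda_X$ lies in $\pD^{\ge2}$, and $\pH^2(\Lambda_X)$ has finite support.

(ii) If $d\ge4$, then the support of $\mathcal Q:=\pH^3(\Lambda_X)$ has dimension $\le1$.

A local system $M$ extends to $X'\smallsetminus\{x\}$ for some \'etale neighborhood $X'$ of $x$. We can assume that $X'$ is induced from an \'etale neighborhood of $x$ in $\mathbb A^n$, and that $\pH^2(\Lambda)$ vanishes on $X'\smallsetminus\{x\}$.

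\subsection{} \emph{The case $d=3$.} A constructible complex $\mathcal F$ on a smooth variety $P$ has a characteristic cycle $CC(\mathcal F)$, see \cite{B}, \cite{S}. It is a conical cycle of dimension $\dim P$ in $T^*P$, additive in $\mathcal F$ and local in the \'etale topology.

For such a cycle $Z$, let $\gamma_x(Z)$ be its first polar multiplicity at $x$. One intersects the projectivization of $Z$ with that of a general rank $2$ subbundle of $T^*P$ near $x$, projects the result to a $1$-cycle on $P$, and takes its multiplicity at $x$. This number is additive in $Z$, is \'etale local, and vanishes for $Z=T^*_xP$. Sawin's theorem \cite{Sw} gives, for a perverse $\Lambda$-sheaf $\mathcal F$,
\[
\dim\mathcal H^{-1}(\mathcal F)_x\le\gamma_x(CC(\mathcal F)).
\]

By 3.1, $M[3]$ is perverse on $X'\smallsetminus\{x\}$. Let $\mathcal F$ be its middle extension to $X'$. Then $\mathcal H^{-1}(\mathcal F)_x=H^2(U,M)$. Away from $x$, our $\mathcal F$ is \'etale locally a sum of $r$ copies of $\Lambda_X[3]$. So $CC(\mathcal F)$ differs from the pullback of $r\,CC(\Lambda_X[3])$ by a multiple of the cotangent fiber at $x$. Hence
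\[
\dim H^2(U,M)\le r\cdot\gamma_x(CC(\Lambda_X[3])).
\]
The cycle $CC(\Lambda_X[3])$ on $T^*\mathbb A^n$ does not depend on $\ell$: the sheaves $\Lambda_X$ for different $\ell$ have the same wild ramification, and wild ramification determines the characteristic cycle \cite{SY}.\qed

\subsection{} Now let $d\ge4$. Let $\Gamma_i\subset\mathbb A^n$ be the one-dimensional components of the support of $\mathcal Q$, and let $q_i$ be the generic rank of $\mathcal Q$ on $\Gamma_i$. These data depend on $\ell$.

\begin{lemma}
The sum $\sum q_i\deg\Gamma_i$ is bounded independently of $\ell$.
\end{lemma}

\begin{proof}
Let $Y$ be the geometric generic hyperplane section of $X$. The functor $\mathcal F\mapsto\mathcal F|_Y[-1]$ is t-exact, since it is, up to shift, a smooth pullback followed by restriction to a geometric generic fiber. So $\Lambda_Y\in\pD^{\ge2}$, and $\pH^2(\Lambda_Y)$ is a skyscraper sheaf of total dimension $\sum q_i\deg\Gamma_i$. As $Y$ is affine, $R\Gamma_c(Y,-)$ is left t-exact. Thus our sum equals $\dim H^2_c(Y,\Lambda)$. The mod $\ell$ Betti numbers of a fixed variety are bounded in $\ell$.\footnote{Excision and cohomological descent along de Jong's alterations reduce this to smooth projective varieties. For those use induction on the dimension, weak Lefschetz, Poincar\'e duality, and independence of $\ell$ of the Euler characteristic.}
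\end{proof}

\subsection{} \emph{The induction step.} Take $f$ as in 2.1. By induction $\dim H^2(U_f,M)=O(r)$. Let $j:W\hookrightarrow X'$ be the complement to $f=0$. The kernel of $H^2(U,M)\to H^2(U_f,M)$ is a quotient of
\[
H^2(U,j_!M)=H^3_x(X',j_!M).
\]

After shrinking $X'$ we have $\mathcal Q|_W=\mathcal L[1]$, where $\mathcal L$ is a local system on a smooth, possibly empty, curve $\Gamma$ closed in $W$. On $W$ one has $M\in\pD^{\ge3}$ and $\pH^3(M)=\mathcal L\otimes M[1]$. The functor $j_!$ is t-exact since $j$ is an affine open embedding, and the costalk at $x$ is left t-exact. Therefore
\[
H^3_x(X',j_!M)=H^1_x(X',j_!(\mathcal L\otimes M))=\bigoplus_b H^0(\eta_b,\mathcal L\otimes M),
\]
where the $\eta_b$ are the generic points of the Henselian branches of $\bar\Gamma$ at $x$. The curve $\Gamma_i$ has at most $\deg\Gamma_i$ branches at $x$. So this space has dimension $\le r\sum q_i\deg\Gamma_i$, which is $O(r)$ by 3.3.\qed

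\begin{remark}
For $\ell\neq p$ the estimate holds also when $d=2$. Here $U$ is regular, so local duality makes $H^2(U,M)$ dual to $H^1(\pi,M^\vee)$. The latter has dimension $O(r)$ since $\pi$ is finitely generated.
\end{remark}

\section{The estimate for $\ell=p$}

\subsection{} For an $\F_p$-local system $M$, put $\CE:=M\otimes\CO_U$. It is a vector bundle of rank $r$ with a $p$-linear endomorphism $F$ whose linearization is an isomorphism. The Artin--Schreier sequence gives
\[
0\to H^1(U,\CE)/(F-1)\to H^2(U,M)\to H^2(U,\CE)^F\to0.
\]
The $A$-module $N:=\Gamma(U,\CE)$ is finite and reflexive, and $H^i(U,\CE)=H^{i+1}_\m(N)$ is Artinian for $i\ge1$.

Put $K^i(N):=\operatorname{Ext}^{n-i}_S(N,S)$, where $S$ is the Henselization of $\CO_{\mathbb A^n,x}$. Its completion is Matlis dual to $H^i_\m(N)$, and on $U$ it equals $K^i(A)\otimes\CE^\vee$. Since $A$ is normal, $\dim K^i(A)\le i-2$ for $i<d$. So for $d\ge3$ the $k$-space $H^1(U,\CE)$ has finite dimension, and $F-1$ is surjective on it. Thus
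\[
H^2(U,M)=H^2(U,\CE)^F\qquad\text{if }d\ge3.
\]
We count these fixed vectors by means of two lemmas.

\subsection{} Let $T$ be an Artinian $A$-module with a $p$-linear endomorphism $F$.

\begin{lemma}
For every $f\in\m$ one has $\dim_{\F_p}T^F\le\dim_kT[f]$.
\end{lemma}

\begin{proof}
Suppose $a:=\dim_kT[f]$ is finite. Then $T$ embeds in $(k((f))/k[[f]])^a$ as a $k[[f]]$-module. So $\dim_k\bar T[f]\le a$ for every quotient $\bar T$ of $T$, since submodules of $k[[f]]^a$ have $a$ generators.

Take for $\bar T$ the quotient by the submodule of $F$-nilpotent elements. Then $T^F$ injects into $\bar T$. It lands in $\bar T[f]$, because for $\eta\in T^F$ one has $F^e(f\eta)=f^{p^e}\eta=0$ for large $e$. Finally, fixed vectors that are independent over $\F_p$ are independent over $k$: apply $F-1$ to a shortest relation in which one coefficient is $1$.
\end{proof}

\subsection{} If $A[1/c]$ is regular, $c\neq0$, then some power $c'$ of $c$ has the following property (\cite{HH}, proof of 3.4). For every nonzero $a\in A$ there are $e$ and an $A$-linear map $A^{1/p^e}\to A$ sending $a^{1/p^e}$ to $c'$. Let $\tau$ be the ideal generated by the elements $c'$ with this property. Its zero set lies in the singular locus.

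\begin{lemma}
Let $\eta\in H^i(U,\CE)$, $i\ge1$. If there is a nonzero $a\in A$ with $aF^e\eta=0$ for all $e\ge 0$, then $\tau\eta=0$. In particular, $\tau$ kills every finite-dimensional $F$-stable $k$-subspace of $H^i(U,\CE)$.
\end{lemma}

\begin{proof}
Since the linearization of $F^e$ is an isomorphism, $aF^e$ identifies with the map $\CE\to\CE\otimes A^{1/p^e}$, $v\mapsto v\otimes a^{1/p^e}$. For suitable $e$, multiplication by $c'$ factors through this map.
\end{proof}

Suppose $d=2$. Then $N$ is Cohen--Macaulay. So for every system of parameters $y_1,y_2$ one has $H^1(U,\CE)[y_1,y_2]\simeq N/(y_1,y_2)N$, and
\begin{equation}
\dim_kH^1(U,\CE)[y_1,y_2]=r\cdot\dim_kA/(y_1,y_2).\tag{4.3.1}
\end{equation}
We can take $y_1,y_2$ in $\tau$. Hence, \emph{for $d=2$, every finite-dimensional $F$-stable subspace of $H^1(U,\CE)$ has dimension $O(r)$.}

\subsection{} \emph{The case $d=3$.} Take $f$ as in 2.1. The curve $U_f$ is regular, so $U$ is regular along it. We can therefore choose $y_1,y_2\in\tau$ such that $f,y_1,y_2$ is a system of parameters. There is an exact sequence
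\[
0\to T_0\to H^1(U_f,\CE)\to H^2(U,\CE)[f]\to0,
\]
where $T_0$ is the image of $H^1(U,\CE)$. This image is finite-dimensional and $F$-stable, so $\dim T_0=O(r)$ by 4.3 applied to $U_f$. Taking Koszul cohomology with respect to $y_1,y_2$ and using (4.3.1) for $U_f$, we get
\[
\dim H^2(U,\CE)[f,y_1,y_2]\le\dim H^1(U_f,\CE)[y_1,y_2]+2\dim T_0=O(r).
\]

Let $T$ be the $A$-submodule of $H^2(U,\CE)$ generated by the fixed vectors. It is $F$-stable, and $\tau T=0$ by 4.3. So $T[f]\subset H^2(U,\CE)[f,y_1,y_2]$, and 4.2 gives $\dim H^2(U,M)=O(r)$.\qed

\subsection{} \emph{The induction step.} Let $d\ge4$ and take $f$ as in 2.1. It is enough to bound the kernel of $H^2(U,\CE)^F\to H^2(U_f,\CE)^F$. An element $\eta$ of the kernel is divisible by $f$. Then $\eta=F^e\eta$ is divisible by $f^{p^e}$ for every $e$, so it lies in the $F$-stable submodule $T:=\bigcap_if^iH^2(U,\CE)$.

The Matlis dual of $T$ is the completion of the quotient of $K^3(N)$ by its $f$-power torsion. This quotient has dimension $\le1$, and $f$ is injective on it. Hence
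\[
\dim_kT[f]=\sum_{\mathfrak p}\operatorname{length}K^3(N)_{\mathfrak p}\cdot\dim_kA/(\mathfrak p,f),
\]
where $\mathfrak p$ runs over the primes with $\dim A/\mathfrak p=1$ and $f\notin\mathfrak p$. Since $K^3(N)_{\mathfrak p}\simeq K^3(A)_{\mathfrak p}^r$, the sum is $O(r)$. Now apply 4.2. This completes the proof of the theorem in 1.4, and so of 1.2(i).\qed

\subsection{} \emph{Proof of Theorem 1.3.} The group $\pi^{\rm ar}$ is finitely generated since $\pi$ is. Let $M$ be an $\F_\ell$-representation of it, and let $\sigma\in\hat{\mathbb Z}$ be the Frobenius. Then $H^2(\pi^{\rm ar},M)$ is an extension of $H^2(\pi,M)^\sigma$ by a quotient of $H^1(\pi,M)$. By 1.4 and the remark in 3.4, it remains to show that $\dim H^2(\pi,M)^\sigma=O(r)$ when $d=2$ and $\ell=p$.

Put $H:=H^1(U,\CE)$, so $H^2(U,M)=H/(F-1)H$. Choose parameters $y_1,y_2\in\tau$ defined over $\F_q$. Put $H_i:=H[y_1^i,y_2^i]$ and $\nu:=2p+1$. By (4.3.1), $\dim_k H_\nu=O(r)$.

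(a) \emph{Every class in $H^2(\pi,M)$ has a representative in $H_\nu$.} The class dies in $H^2(\pi,M')$ for some local system $M'\supset M$. Let $\CE'$ be the corresponding bundle, and let $\iota:H\to H^1(U,\CE')$ be the induced map. The kernel of $\iota$ is the image of $\Gamma(U,\CE'/\CE)$. It is finite-dimensional and $F$-stable, so $\tau$ kills it.

If $\eta\in H$ represents our class, then $\iota\eta=Fw-w$ for some $w$. We may subtract $\iota v$ from $w$ and $(F-1)v$ from $\eta$, for any $v\in H$. The image of $w$ in $H^1(U,\CE'/\CE)$ is fixed, so $y_1w$ and $y_2w$ lie in $\iota H$ by 4.3. As $H$ is $y_1$-divisible, we can arrange that $y_1w=0$. Write $y_2w=\iota v$. Then $y_1v\in\ker\iota$, so $y_1^2v=0$. The module $H[y_1^2]=H^1_\m(N/y_1^2N)$ is $y_2$-divisible, so after a second correction $y_1^2w=y_2w=0$. Now $y_1^{2p}$ and $y_2^{2p}$ kill $\iota\eta$, hence $\eta\in H_\nu$.

(b) \emph{If $w\in H$ and $\eta:=Fw-w$ lies in $H_\nu$, then $w\in H_{\nu+1}$.} Choose a nonzero $a\in A$ that kills $w$. Since $F^ew=w+\sum_{j<e}F^j\eta$, one has $aF^e(y_i^\nu w)=0$ for all $e$. By 4.3, $y_i^{\nu+1}w=0$.

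By (b), $H_\nu\cap(F-1)H=H_\nu\cap(F-1)H_{\nu+1}$ is a closed subgroup of the vector group $H_\nu$, defined over $\F_q$. The quotient is a connected unipotent group of dimension $O(r)$, so it has $q^{O(r)}$ points over $\F_q$. By (a), the group of these points contains $H^2(\pi,M)^\sigma$.\qed

\section{A surface singularity with infinitely many relations}

We prove 1.2(ii). The plan is as follows. In a suitable unramified tower of curves over $\F_q$, we find functions $\varphi$ that have only finitely many polar parts, but take infinitely many values $c$ over one point. The Artin--Schreier classes of the $\varphi/t$ then all become unramified over one curve $C$, defined over a Henselian field $K\ni t$. Multiplying them by the class of a loop in a special fiber of $C$, and taking traces, we get classes in $H^2(C,\F_p)$ that determine $c$ up to a finite ambiguity. These classes extend to the regular locus of one normal model of $C$, and they are detected at its singular points.

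Unless indicated otherwise, cohomology has coefficients $\F_p$.

\subsection{} Towers of the following kind go back to Ihara \cite{I}. For the use of projective Galois representations cf.\ \cite{FKV}.

\begin{lemma}
There are a smooth projective geometrically connected curve $E$ over a finite field $\F_q\subset k$, distinct points $e_0,e_1,e_\infty\in E(\F_q)$, and connected \'etale Galois coverings $E_i\to E$, $i\ge1$, such that $e_\infty$ splits completely in every $E_i$, and the residue degrees over $e_1$ are unbounded.
\end{lemma}

\begin{proof}
Consider the moduli space over $\bar\F_p$ of principally polarized abelian surfaces with a level structure of level $\ge3$ prime to $p$. Some component contains both the square $e_\infty$ of a supersingular elliptic curve and the square $e_1$ of an ordinary one. Its minimal compactification \cite{FC} is a projective threefold with one-dimensional boundary. Two general hypersurfaces of large degree through $e_1$ and $e_\infty$ cut out an irreducible curve that misses the boundary. Let $E$ be its normalization, and lift the two points to $E$.

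Descend the data to a field $\F_q$ so large that there is a third rational point $e_0$, and the Frobenius at $e_\infty$ is a scalar. For $\ell\ne p$, the Tate module gives $\pi_1(E)\to PGL_4(\mathbb Z_\ell)$. The Frobenius at $e_\infty$ maps to $1$, and the one at $e_1$ to an element of infinite order. Let $E_i$ correspond to the reduction modulo $\ell^i$.
\end{proof}

Put $m:=2g(E)+1$. Let $V_i\subset\F_q(E_i)$ be the space of functions that have poles only over $e_\infty$, of order $\le m$, and vanish over $e_0$. Choose $z_i\in E_i(k)$ over $e_1$. The pullback of $me_\infty-e_0-e_1$ to $E_i$ has degree $>2g(E_i)-2$. So, by Riemann--Roch, evaluation at $z_i$ maps $V_i$ onto the residue field of $z_i$. Thus
\begin{equation}
\text{the set }\{\varphi(z_i):\ i\ge1,\ \varphi\in V_i\}\subset k\text{ is infinite.}\tag{5.1.1}
\end{equation}

Fix a local parameter $u\in\F_q(E)$ at $e_\infty$. Fix $h_0,h_1\in\F_q(E)$ whose polar divisors are $me_0$ and $me_1$.

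\subsection{} \emph{The curve $C$ and the classes $a_\varphi$.} Let $R_0$ be the Henselization of $k[t]$ at $t=0$, and $K_0$ its fraction field. In $K_0(E)$ put $\xi:=(t^mh_1)^{-1}$. Adjoin to this field a root $\zeta$ of
\begin{equation}
\zeta^2+\xi\zeta=\xi^3+t,\tag{5.2.1}
\end{equation}
and roots of the finitely many equations
\begin{equation}
w^p-w=\alpha u^{-j}/t,\qquad\alpha\in\F_q,\quad1\le j\le m.\tag{5.2.2}
\end{equation}
After a finite extension of constants, we get the function field $L$ of a smooth projective geometrically connected curve $C$ over a finite extension $K$ of $K_0$, with $C(K)\ne\emptyset$. Let $R$ be the normalization of $R_0$ in $K$. Put $C_i:=C\times_EE_i$, a finite \'etale covering of $C$.

For $\varphi\in V_i$, let $a_\varphi$ be the Artin--Schreier class of the rational function $\varphi/t$ on $C_i$. It can ramify only over $e_\infty$. Every point of $E_i$ over $e_\infty$ is $\F_q$-rational, so the polar part of $\varphi$ there is $\sum_{j=1}^m\alpha_ju^{-j}$ with $\alpha_j\in\F_q$. By (5.2.2), $a_\varphi$ is unramified at these points too. Thus $a_\varphi\in H^1(C_i)$.

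For $c\in k$, let $\chi_c\in H^1(K)$ be the Artin--Schreier class of $c/t$. The homomorphism $c\mapsto\chi_c$ has finite kernel, since it is injective over $K_0$.

\subsection{} \emph{The classes $b_i$.} Let $\CT$ be the projective plane cubic (5.2.1) over $R_0$. It is a regular scheme. Its special fiber $\CT_0$ is irreducible, with a node at $\xi=\zeta=0$.

Let $\CY$ be the normalization in $L$ of the closure of the image of $C$ in $\CT\times_{\F_q}E$. It is a projective model of $C$ over $R$, with connected special fiber $\CY_0$. Since $h_1^{-1}=t^m\xi$, the map $\CY\to\CT$ is finite over the node, and every point over the node maps to $e_1\in E$.

\begin{lemma}
There are a point $Q\in\CY_0$ over the node and $\theta\in H^1_Q(\CY_0)$ whose image $b\in H^1(\CY_0)=H^1(\CY)$ is nonzero. The restriction of $b$ to $C_{\bar K}$ is nonzero.
\end{lemma}

\begin{proof}
Let $Q\in\CY_0$ be a closed point and $\ell$ any prime. The exact sequence of local cohomology shows that $H^1_Q(\CY_0,\F_\ell)\to H^1(\CY_0,\F_\ell)$ is zero if and only if the number of branches at $Q$ equals the number of connected components of $\CY_0\smallsetminus\{Q\}$. This condition does not depend on $\ell$.

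Take $\ell$ prime to $[L:K_0(\xi,\zeta)]$. The generator of $H^1(\CT_0,\F_\ell)=H^1(\CT,\F_\ell)$ comes from a class on $\CT_0$ supported at the node. By the choice of $\ell$ it stays nonzero over $L$, hence on $\CY$ and on $\CY_0$. So the condition fails at some $Q$ over the node. This gives $\theta$.

Since $\CY$ is normal, $b|_C\ne0$. If $b$ vanished on $C_{\bar K}$, then $b|_C$ would come from $H^1(K)$, so it would be nonzero on a $K$-point of $C$. But such a point extends to $\Spec R\to\CY$, and $R$ is strictly Henselian.
\end{proof}

Put $\CY_i:=\CY\times_EE_i$ and $Q_i:=(Q,z_i)$. By excision, $\theta$ defines a class with support in $Q_i$ on the special fiber $\CY_{i,0}$. Let $b_i\in H^1(\CY_{i,0})=H^1(\CY_i)$ be its image. Under the trace for the \'etale covering $\CY_i\to\CY$, one has $\tr b_i=b$.

\subsection{} We compute the products on the generic fiber.

\begin{lemma}
(i) For $\varphi\in V_i$ and $c:=\varphi(z_i)$, one has $\tr(a_\varphi\cup b_i)=\chi_c\cup b$ in $H^2(C)$.

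(ii) The map $k\to H^2(C)$, $c\mapsto\chi_c\cup b$, has finite kernel.
\end{lemma}

\begin{proof}
(i) By the projection formula it is enough to show that $(a_\varphi-\chi_c)\cup b_i=0$. Let $\Psi$ be the restriction to $\CY_{i,0}$ of the derived direct image of $\F_p$ under $C_i\hookrightarrow\CY_i$. By proper base change, $H^*(C_i)=H^*(\CY_{i,0},\Psi)$ as modules over $H^*(\CY_i)$.

On $\CY_{i,0}$, the morphism $b_i:\F_p\to\F_p[1]$ factors through the skyscraper sheaf at $Q_i$. Tensoring with $\Psi$, we see that multiplication by $b_i$ on $H^1(C_i)$ factors through
\[
H^1(\Psi_{Q_i})=H^1(\Spec\CO[1/t]),
\]
where $\CO$ is the Henselian local ring of $\CY_i$ at $Q_i$. In this group, $a_\varphi-\chi_c$ is the Artin--Schreier class of $(\varphi-c)/t$. Now
\[
\bigl((\varphi-c)/t\bigr)^m=(\varphi-c)^mh_1\cdot\xi,
\]
and $(\varphi-c)^mh_1$ is regular at $z_i$. As $\CO$ is normal, $(\varphi-c)/t\in\CO$. As $\CO$ is strictly Henselian, the class is zero.

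(ii) Put $D:=H^1(C_{\bar K})$, a finite Galois module. By 5.3, $b$ gives an embedding $\F_p\hookrightarrow D$. In the Hochschild--Serre spectral sequence, $\chi\cup b$ has a component in $E_\infty^{1,1}\subset H^1(K,D)$. Up to sign, it is the image of $\chi$ under $H^1(K,\F_p)\to H^1(K,D)$. The kernel of this map is a quotient of $H^0(K,D/\F_p)$, so it is finite. The kernel of $c\mapsto\chi_c$ is finite by 5.2.
\end{proof}

\subsection{} \emph{Proof of Theorem 1.2(ii).} Let $\CX$ be the normalization in $L$ of the projective line over $R$ with coordinate $t^mh_0$. It is another normal projective model of $C$. Its singular locus $\Sigma$ is a finite subset of the special fiber $\CX_0$. Put $\CX^\circ:=\CX\smallsetminus\Sigma$.

Let $v$ be the valuation of a component of $\CX_0$. Then $v(h_0)=-m\,v(t)$, so the center of $v$ on $E$ is $e_0$. The covering $C_i\to C$ and the class $b_i$ are unramified over $v$, because they extend over the proper model $\CY$. For $\varphi\in V_i$, the function $\varphi^mh_0$ is regular over $e_0$. So $\varphi/t$ is integral over $v$, and $a_\varphi$ is unramified over $v$ as well.

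By Zariski--Nagata purity, $C_i$ extends to a finite \'etale covering of $\CX^\circ$, and $a_\varphi$, $b_i$ extend to this covering. We get classes
\[
\epsilon_\varphi:=\tr(a_\varphi\cup b_i)\in H^2(\CX^\circ),\qquad i\ge1,\ \varphi\in V_i.
\]
Each of them vanishes on some finite \'etale covering of $\CX^\circ$. By 5.4 and (5.1.1), infinitely many of them are distinct.

For $P\in\Sigma$, let $U_P$ be the punctured Henselization of $\CX$ at $P$. Excision gives an exact sequence
\[
H^2(\CX)\to H^2(\CX^\circ)\to\bigoplus_{P\in\Sigma}H^2(U_P).
\]
Here $H^2(\CX)=H^2(\CX_0)=0$, since $\CX_0$ is a proper curve over $k$ and the coefficients are $\F_p$. So for some $P$ the $\epsilon_\varphi$ have infinitely many distinct restrictions to $U_P$. They all lie in $H^2(\pi_1(U_P),\F_p)$, which is therefore infinite. By the criterion in 1.4, $\pi_1(U_P)$ is not finitely presented.

Finally, $R$ is the Henselian local ring of a point on a smooth $k$-curve, and $\CX$ descends to an \'etale neighborhood of that point. So $U_P$ is the punctured Henselization of a normal surface over $k$.\qed

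\begin{thebibliography}{SGA2}

\bibitem[B]{B} A.~Beilinson, \emph{Constructible sheaves are holonomic}, Selecta Math. 22 (2016).

\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein, P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[CST]{CST} J.~Carvajal-Rojas, K.~Schwede, K.~Tucker, \emph{Fundamental groups of $F$-regular singularities via $F$-signature}, Ann. Sci. \'ENS 51 (2018).

\bibitem[ESS]{ESS} H.~Esnault, M.~Shusterman, V.~Srinivas, \emph{Finite presentation of the tame fundamental group}, arXiv:2102.13424.

\bibitem[FC]{FC} G.~Faltings, C.-L.~Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[FKV]{FKV} G.~Frey, E.~Kani, H.~V\"olklein, \emph{Curves with infinite $K$-rational geometric fundamental group}, in: Aspects of Galois theory, Cambridge Univ. Press, 1999.

\bibitem[HH]{HH} M.~Hochster, C.~Huneke, \emph{Tight closure and strong $F$-regularity}, M\'em. Soc. Math. France 38 (1989).

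\bibitem[I]{I} Y.~Ihara, \emph{Some remarks on the number of rational points of algebraic curves over finite fields}, J. Fac. Sci. Univ. Tokyo 28 (1981).

\bibitem[ILO]{ILO} L.~Illusie, Y.~Laszlo, F.~Orgogozo, \emph{Travaux de Gabber sur l'uniformisation locale et la cohomologie \'etale des sch\'emas quasi-excellents}, Ast\'erisque 363--364 (2014).

\bibitem[K]{K} N.~Katz, \emph{Local-to-global extensions of representations of fundamental groups}, Ann. Inst. Fourier 36 (1986).

\bibitem[LSS]{LSS} M.~Lara, V.~Srinivas, J.~Stix, \emph{Fundamental groups of proper varieties are finitely presented}, Adv. Math. (2024).

\bibitem[L]{L} A.~Lubotzky, \emph{Pro-finite presentations}, J. Algebra 242 (2001).

\bibitem[Sai]{Sai} M.~Sa\"idi, \emph{On \'etale fundamental groups of formal fibres of $p$-adic curves}, arXiv:1909.08992.

\bibitem[S]{S} T.~Saito, \emph{The characteristic cycle and the singular support of a constructible sheaf}, Invent. Math. 207 (2017).

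\bibitem[SY]{SY} T.~Saito, Y.~Yatagawa, \emph{Wild ramification determines the characteristic cycle}, Ann. Sci. \'ENS 50 (2017).

\bibitem[Sw]{Sw} W.~Sawin, \emph{Bounds for the stalks of perverse sheaves in characteristic $p$ and a conjecture of Shende and Tsimerman}, Invent. Math. 224 (2021).

\bibitem[SGA1]{SGA1} A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, arXiv:math/0206203.

\bibitem[SGA2]{SGA2} A.~Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux}, arXiv:math/0511279.

\bibitem[Su]{Su} T.~Suzuki, \emph{Finite generation of nilpotent quotients of fundamental groups of punctured spectra}, arXiv:2207.01563.

\end{thebibliography}

\end{document}
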